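\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}

\begin{document}

\title[Concentration and blow-up of small solutions]{Concentration and blow-up of small data solutions to the cubic Schr\"odinger equation on product space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on $\R\times\T^d$, where $\T^d$ is the square torus and $d$ is large. We show that smallness in a Sobolev space, of any order, gives no long time control of the solution. For both signs of the nonlinearity, the solution with generic $H^s$ data is unbounded in $L^\infty$. For the focusing sign we construct smooth compactly supported data, arbitrarily small in $H^s$, whose solutions blow up in finite time. The proof uses the real direction to switch resonant interactions off at prescribed times. The resulting cascade amplifies two correlated random waves, and their collision emits a converging wave.
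\end{abstract}

\maketitle

\section{Introduction}

We consider the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\Big(i\partial_t+\frac12\Delta\Big)u=\mu|u|^2u,\qquad u(0)=u_0,
\end{equation}
on $\R\times\T^d$, with $\T=\R/2\pi\Z$. The equation is defocusing for $\mu=1$ and focusing for $\mu=-1$. Its solutions conserve the mass and the energy
\[
\int|u|^2,\qquad \int|\nabla u|^2+\mu|u|^4 .
\]
For $s>\frac{d+1}2$ it is locally well-posed in $H^s$. A solution continues, and keeps any additional regularity, as long as it stays bounded in $L^\infty$. Our purpose is to decide whether small smooth solutions stay small when $d$ is large.

The known small data results on product spaces are positive. For $d\le3$ the energy controls the solution, and small $H^1$ data give global solutions; see \cite{IP,YYZ} for the critical case $d=3$. With two or more real directions, small smooth solutions scatter whatever the dimension of the torus \cite{TV}. On $\R\times\T^d$ with $d\le4$, Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved global existence, $t^{-1/2}$ decay and modified scattering for small localized data. Liu \cite{Liu} lowered the regularity in their theorem by the wave packet method of \cite{IT1}. The restriction $d\le4$ enters both proofs through an $H^1$ estimate for the resonant system. For data without localization, Ifrim and Tataru \cite{IT2} conjecture that one dimensional cubic defocusing flows have global dispersive solutions for all small data, and they have proved this for several classes of equations. One may view \eqref{nls} as a one dimensional flow with infinitely many components, and ask for the same conclusion.

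In the other direction, high Sobolev norms of small solutions can grow. This was shown for finite times in \cite{CKSTT}, for infinite time on $\R\times\T^d$ in \cite{HPTV}, and recently for infinite time on $\T^2$ by Chen \cite{Ch1,Ch2}. These solutions are global, and their growth is a transfer of a small amount of mass to high frequency. Finite time blow-up is classical for the focusing equation \cite{Gl,Ka}. It is now known for several energy-supercritical defocusing equations as well \cite{MRRS,CGSS,BCGS,OA}. Those constructions start from large data.

We show that in high dimension a small solution can become large in amplitude, even for the defocusing equation.

\begin{theorem}\label{thm1}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, $s>\frac{d+1}2$ and $\mu=\pm1$. Then:

(a) For every $\epsilon>0$ there is $u_0\in C_c^\infty(\R\times\T^d)$ with $\|u_0\|_{H^s}<\epsilon$ such that the solution of \eqref{nls} satisfies $\|u(t)\|_{L^\infty}>1/\epsilon$ at some positive time.

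(b) The data whose maximal forward solution is unbounded in $L^\infty$ form a dense $G_\delta$ subset of $H^s(\R\times\T^d)$.
\end{theorem}

For the focusing sign, the concentration ends in a singularity.

\begin{theorem}\label{thm2}
Let $d\ge d_0$ and $\mu=-1$. For every $s$ and every $\epsilon>0$ there is $u_0\in C_c^\infty(\R\times\T^d)$ with $\|u_0\|_{H^s}<\epsilon$ whose solution blows up in finite time.
\end{theorem}

Since $d_0$ does not depend on $s$, small data global regularity fails in every Sobolev norm on one fixed flat manifold.

\begin{remark}
We do not optimize $d_0$. Our data have a very long support in $x$, so they are not small in the weighted norms of \cite{HPTV,Liu}, and we do not decide what happens to small weighted data. In the defocusing case we do not decide whether the amplitude in Theorem \ref{thm1}(b) diverges in finite or in infinite time.
\end{remark}

The proof has three parts. In Section \ref{s2} we work with incoming waves, for which the resonant system governs the dynamics over a long interval of $\log|t|$. We center different Fourier modes at different points $x_j$. The interaction of three modes then carries a phase $e^{i\Omega/|t|}$, where $\Omega$ depends on their centers. So the interaction is active for $|t|\gg|\Omega|$ and is switched off afterwards. With these switches we move a polynomially small amount of mass to high frequency. There an exponential instability raises negligibly small seeds to two prescribed eigenfunctions $g_1,g_2$.

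A free wave on the square torus is periodic in time. A concentrating wave that is built up slowly therefore focuses many times while it is being built. In Section \ref{s3} we create one in a single event instead. We take $g_1,g_2$ random, so that neither concentrates, but correlated, so that the mean of $g_1\overline{g_2}$ along the flow is a converging wave. The two waves meet only once, because they move with different velocities in $x$. In Section \ref{s4} we pass to the full equation and prove Theorem \ref{thm1}. In Section \ref{s5} we prove Theorem \ref{thm2} by a virial argument for the difference of two solutions. Two stability lemmas are collected in Section \ref{s6}.

Several ingredients have antecedents. The generic placement of resonant rectangles comes from \cite{CKSTT}. Nested squares appear in \cite{CF}. Chen \cite{Ch2} uses them with low frequency auxiliary modes, small shifts that remove unwanted resonances, and a fixed loss at each level. The idea of a cascade run as a circuit of timed gates is due to Tao \cite{Tao}. Section \ref{s3} imitates holography and phase conjugation in optics, and linear focusing as a source of large amplitude is studied in \cite{BS}. The virial argument combines the Dirichlet boundary sign of Kavian \cite{Ka}, the partial variance of Martel \cite{Ma}, and a positive energy criterion of the type in \cite{HPR}.

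\subsection{Standard notations}
We may assume that $s$ is a positive integer. Put $n=d-46$, and let $N$ be a large parameter. In exponents such as $N^C$, the letter $C$ denotes an absolute constant which may change from line to line. It does not depend on $d$, on $s$, or on the number of derivatives taken. We first choose $n$ large in terms of these constants, and then let $N\to\infty$; the symbol $o(1)$ refers to this limit. Implicit constants in $\lesssim$ may depend on everything except $N$. A quantity is \emph{logarithmic} if it is $O((\log N)^C)$.

Choose $J$ with $N^{10}\le2^J<2N^{10}$. Choose a prime $Q\equiv3\pmod4$ comparable to a large constant times $J^2$. Put
\[
\Lambda=N^{1/(100s)},\qquad B=N^{-3n/16}.
\]
Fix a nonzero $\varphi\in C_c^\infty((1,2))$ with $0\le\varphi\le1$.

We work on $\R\times\Y$, where $\Y$ has normalized measure and variables
\[
Y=(z,y,\zeta,\eta)\in\Y=\T^3\times\T^n\times(\R/6\pi\Z)^6\times(\R/2\pi Q\Z)^{37}.
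\]
If $u$ solves \eqref{nls} there, then so does
\begin{equation}\label{scale}
3Q\,u(9Q^2t,3Qx,3QY)
\end{equation}
on $\R\times\T^d$. This multiplies the $H^s$ norm by at most a constant times $Q^{s+1}$. All our solutions are odd in each of $z_1,z_2,z_3$.

\subsubsection{Norms}
Let $\|f\|_H$ and $\|f\|_W$ be the sums of the $L^2$ and $L^\infty$ norms, respectively, of all derivatives of order at most $k$ built from
\[
N^{-1}\partial_y,\qquad N^{-6}\partial_x,\quad N^{-6}\partial_z,\quad N^{-6}\partial_\zeta,\quad N^{-6}\partial_\eta .
\]
We use the same notation for functions of $Y$ alone. Every estimate below holds for each fixed $k\ge4d$, so we may raise $k$ freely. The Sobolev inequality reads
\begin{equation}\label{sob}
\|f\|_{L^\infty}\le N^{n/2+C}\|f\|_H .
\end{equation}
At time $t$ we put $\|f\|_\Sigma=\|f\|_H+\|(x+it\partial_x)f\|_H$. The norm $\|f\|_{\Sigma^\infty}$ is defined in the same way, with $L^2_{x,Y}$ replaced by $L^2_xL^\infty_Y$.

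\subsubsection{Forms}
The resonant form on $\Y$ is the time average
\[
\cR[f,g,h]=\operatorname*{avg}_t\ e^{-it\Delta/2}\Big(e^{it\Delta/2}f\cdot\overline{e^{it\Delta/2}g}\cdot e^{it\Delta/2}h\Big).
\]
It keeps exactly the triples of frequencies with $(\mathbf k_a-\mathbf k_b)\cdot(\mathbf k_c-\mathbf k_b)=0$.

\section{The Resonant System}\label{s2}

\subsection{The frequency set}
We use a finite set of \emph{nodes}. The initial nodes are $A_{0,l}$, $P_l$ and $Z$, where $l\in\Z/4\Z=\{1,2,3,4\}$. The other nodes are introduced by the following \emph{rectangles}, each written as an old diagonal followed by a new diagonal:
\[
\begin{array}{lll}
\text{level }r,\ 0\le r<J:&(A_{r,l},A_{r,l+1}\mid A_{r+1,l},O_{r,l}),&l\in\Z/4\Z,\\
\text{level }J:&(A_{J,l},P_l\mid P_l',K_l),&l\in\Z/4\Z,\\
\text{level }J+1:&(P_l,P_l'\mid S_l,S_l'),&l=1,2.
\end{array}
\]
The nodes $S_l,S_l'$ are called \emph{spherical}, and all others \emph{simple}. A triple $(a,b,c)$ of nodes is \emph{trivial} if $b\in\{a,c\}$. It is \emph{marked} if $\{a,c\}$ is a diagonal of one of these rectangles and $b$ lies on the other diagonal. In either case it has an output $j$, namely the remaining entry or the fourth vertex, and we write $(a,b,c)\to j$.

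We attach to each node the following data.
\begin{itemize}
\item The profile $\mathbf n_j$ is $(2,1,1)$ for $P_1,P_1'$, is $(1,2,1)$ for $P_2,P_2'$, and is $(1,1,2)$ for $P_l,P_l'$ with $l=3,4$. It is $(1,1,1)$ for all other nodes.
\item The eigenvalue $\nu_j$ is $|\mathbf n_j|^2$ for simple nodes, $R+1$ for $S_1,S_1'$, and $R$ for $S_2,S_2'$. Here $R=2^{J-3}-2Q^2$.
\item The center $\mathbf c_j\in\R^6$ is $e_2/3$ for $P_2,P_2',S_2,S_2'$, and $0$ otherwise.
\end{itemize}

\begin{lemma}\label{freq}
There are $p_j\in Q^{-1}\Z^{37}$ with $|p_j|\lesssim N^5$ such that:

(a) On each rectangle, both $p_j$ and $|p_j|^2+\nu_j$ have the same sum on the two diagonals.

(b) If $(a,b,c)$ is neither trivial nor marked, then $(p_a-p_b)\cdot(p_c-p_b)\notin\frac19\Z$.

(c) The momenta of $A_{0,l},O_{r,l},K_l,P_l,Z$ are logarithmic. So are $p_{S_1}-p_{S_2}$ and $|p_{S_1}|^2-|p_{S_2}|^2$.
\end{lemma}

\begin{proof}
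We first choose distinct points $\tau_j\in\mathbb F_Q^2$ which form the listed rectangles and no other right angle. The form $|\tau|^2$ is anisotropic because $Q\equiv3\pmod 4$. A circle of nonzero radius has $Q+1$ points, and it meets a line or another circle in at most two points. Choose the nine initial points with no right angle, and then treat the rectangles in order.

Let $\tau_a,\tau_c$ be the old diagonal, with midpoint $o$. The new points are $\tau$ and $\tau'=2o-\tau$, where $\tau$ lies on the circle $(\tau-\tau_a)\cdot(\tau-\tau_c)=0$. The pair $\{a,c\}$ is not a diagonal of an earlier rectangle. Hence no other old point lies on this circle.

A right angle formed by one new point and two old points puts the new point on a line or on a circle. By the last observation, that circle differs from ours unless the triple is marked. Next let $e$ be an old point. Then $(\tau-e)\cdot(\tau'-e)=(\tau_a-e)\cdot(\tau_c-e)$, which vanishes only for marked triples. Also
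\[
(\tau'-\tau)\cdot(e-\tau)=2|\tau_a-o|^2-2(\tau-o)\cdot(e-o)
\]
vanishes at most on a line. Together with the old points, these conditions exclude $O(J^2)$ choices of $\tau$. So a choice remains.

Now lift the points to $\Z^2$. The initial points are taken in $[0,Q^2)^2$. By Hensel's lemma, so is the first new point $\tau$ of each rectangle, with $(\tau-\tau_a)\cdot(\tau-\tau_c)\equiv0\pmod{Q^2}$. The second new point is $\tau_a+\tau_c-\tau$. It never belongs to an old diagonal.

Write $p_j=(p_j^1,p_j^2,p_j^3,\tau_j/Q)$, with $p^1_j\in\Z[i]$, $p^2_j\in\Z$ and $p^3_j\in(\Z^4)^8$. The second new vertex of each rectangle is defined by additivity. For the other nodes put
\begin{gather*}
p^1_{A_{r,l}}=i^l(1+i)^r,\quad p^1_{P_l'}=p^1_{A_{J,l}},\quad p^1_{S_l}=\tfrac14\big(p^1_{A_{J,1}}+p^1_{A_{J,2}}\big),\quad p^1_{P_l}=p^1_Z=0,\\
p^2_{A_{r,l}}=(-1)^l2Q(J+1-r),\quad p^2_{P_l}=-p^2_{A_{J,l}},\quad p^2_{P_l'}=p^2_{S_l}=p^2_Z=0.
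\end{gather*}
Let $p^3=0$ at the initial nodes. If $j$ is the first new vertex of the rectangle with level $r$ and index $l$, we take $p_j^3$ in the copy of $\Z^4$ labeled $(r\bmod2,l)$.

Condition (a) asks that $(p_j-p_a)\cdot(p_j-p_c)$ equal $0$ at levels $r\le J$, and $6-\nu_{S_l}$ at level $J+1$. The last component contributes an integer of modulus at most $2Q^2$, and the third contributes $|p_j^3|^2$. The first two contribute a logarithmic integer $\le-4Q^2$ at levels $r\le J$, and $-2^{J-3}$ at level $J+1$. Thus $|p^3_j|^2$ has to be a certain nonnegative logarithmic integer. Lagrange's four square theorem supplies $p_j^3$. Part (b) follows from the choice of $\tau_j$, and (c) from the formulas.
\end{proof}

Let $\mathcal E_j$ be the space of eigenfunctions of $-\Delta_{z,y,\zeta}$ on $\T^3\times\T^n\times\T^6$ with eigenvalue $\nu_j$, which are odd in each $z_i$ and whose $z$-frequencies are congruent to $\mathbf n_j$ modulo $2$. Put
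\[
\cH_j=e^{i(\mathbf c_j\cdot\zeta+p_j\cdot\eta)}\mathcal E_j .
\]
For a simple node, $\nu_j$ is the least eigenvalue allowed by these parities. So $\mathcal E_j$ is spanned by $\psi_j=\prod_i\sqrt2\sin(\mathbf n_{j,i}z_i)$, and we write $\phi_j$ for the corresponding element of $\cH_j$. On each $\cH_j$ the linear flow acts by a translation and a phase. It therefore preserves the norm $W$.

\begin{lemma}\label{closed}
Suppose that $(a,b,c)$ does not contain both a node in $\{S_1,S_1'\}$ and a node in $\{S_2,S_2'\}$. Then $\cR[\cH_a,\cH_b,\cH_c]\subset\cH_j$ if $(a,b,c)\to j$. If the triple is neither trivial nor marked, then $\cR[\cH_a,\cH_b,\cH_c]=0$.
\end{lemma}

\begin{proof}
The second claim follows from Lemma \ref{freq}(b), since the variables $z,y,\zeta$ contribute an element of $\frac19\Z$ to the resonance function. For the first claim, oddness, parities and momenta are clear. It remains to check the eigenvalue.

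If the three centers agree, a Galilean transformation reduces the claim to Lemma \ref{freq}(a). If all three nodes are simple, each has a single $\zeta$-frequency, and the claim again follows from Lemma \ref{freq}(a). The remaining triples are trivial, say $a=b$, with $\mathbf c_a\ne\mathbf c_c$. If $a$ is simple, the interaction changes only the $z$-frequency, so the centers play no role.

If $a$ is spherical, then $c$ is simple. Let $(k_z,k_y,k_\zeta+\mathbf c_c)$ be an output frequency, with $k_\zeta\in\Z^6$. Resonance says that its distance from $(0,0,\mathbf c_a)$ is the same as for the input from $c$:
\[
|k_z|^2+|k_y|^2+|k_\zeta\pm e_2/3|^2=\nu_c+\tfrac19 .
\]
Since $|k_z|^2\ge\nu_c$, this forces $k_y=0$, $k_\zeta=0$ and $|k_z|^2=\nu_c$.
\end{proof}

\subsection{The asymptotic equation}
Below we choose times $0<\sigma_0<\dots<\sigma_{J+1}\le N^C$ with gaps $\gtrsim1$, and then $m=N^{-C_0}$ with $C_0$ a large absolute constant. Put
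\[
\log T=N\sigma_{J+1}/m\le N^C,\qquad T_r=Te^{-\sigma_r/m}=T^{1-o(1)} .
\]
Also choose $T_*\in36\pi Q^2\Z$ with $T_*\sim T^{1/\sqrt N}$. Then $e^{iT_*\Delta_Y/2}$ is the identity. Moreover $T_*=T^{o(1)}$, while any fixed power of $NT^{1/N}$ is $T_*^{o(1)}$.

The solution starts at time $-T$. The wave at node $j$ is centered at a point $x_j$. We take
\[
x_{A_{r,l}}=\sqrt{T_r},\qquad x_{P_l}=(-1)^l\frac{\sqrt{T_J}}3,\qquad x_{P_l'}=(-1)^l\frac{T_{J+1}}{\sqrt{T_J}},\qquad x_{S_l}=x_Z=0,
\]
and define the other $x_j$ by additivity on rectangles. Put $\Omega_{abc}=(x_a-x_b)(x_c-x_b)$. This vanishes for trivial triples, and $|\Omega_{abc}|\sim T_r$ for marked triples of level $r$. All nonzero $x_j$ have size $T^{1/2-o(1)}$. The point $x_{S_l'}$ has sign $(-1)^l$, and it lies at distance $T^{1/2-o(1)}$ from every other $x_j$.

For $G_j(t,v)\in\cH_j$ and $t<0$, define
\begin{equation}\label{Uj}
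U_j(t,x)=|t|^{-1/2}e^{i(x-x_j)^2/2t}\,e^{it\Delta_Y/2}G_j\Big(t,\frac{x-x_j}t\Big).
\end{equation}
The asymptotic equation for these profiles is
\begin{align}
i\partial_tG_j&=\frac\mu{|t|}\sum_{(a,b,c)\to j}e^{i\Omega_{abc}/|t|}\,\cR[G_a,G_b,G_c],&&|t|\ge T^{3/4},\label{I}\\
i\partial_tG_j&=\frac\mu{|t|}\sum_{\substack{(a,b,c)\to j\\ \text{trivial}}}\cR[G_a,G_b,G_c],&&|t|<T^{3/4}.\label{II}
\end{align}
In \eqref{I} all factors are evaluated at $v$. In \eqref{II} the factor $G_a$ is evaluated at $v+(x_j-x_a)/t$, and similarly for $b$ and $c$. Equation \eqref{I} conserves $\sum_j\|G_j(v)\|_{L^2}^2$, and \eqref{II} conserves each $\|G_j(v)\|_{L^2}$.

Define $f_1,f_2,f_3$ by their Fourier transforms
\[
\hat f_1(v)=\hat f_2(-v)=\Lambda^{-1}\varphi(v/\Lambda),\qquad \hat f_3(v)=\hat f_1(v-4\Lambda).
\]
The profiles at $S_l,S_l'$ will be supported in $\operatorname{supp}\hat f_l$, and the profile at $Z$ in $\operatorname{supp}\hat f_3$. All other profiles will be supported in $|v|\le4\Lambda$. Then $U_{S_1},U_{S_1'}$ are supported in $x<0$, and $U_{S_2},U_{S_2'}$ in $x>0$. So the triples excluded in Lemma \ref{closed} never occur.

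We call $g_l\in\cH_{S_l}$ \emph{admissible} if $\|g_l\|_W\le N^CB$, and if each of its modes has $z_l$-frequency of modulus at least $100$ and the other two $z$-frequencies equal to $\pm1$. Let $g_l'\in\cH_{S_l'}$ be obtained from $g_l$ by conjugating its factor in $\mathcal E_{S_l}$.

\begin{prop}\label{ode}
Let $g_1,g_2$ be admissible. There is a solution of \eqref{I}, \eqref{II} on $[-T,-T_*/2]$, smooth in $v$ and with the supports above, such that:

(a) $\sum_j\sup_v\|G_j(t,v)\|_W\le N^{-1/2}$.

(b) For each $k$ we have $\|\partial_v^kG_j\|_H\le T^{o(1)}$. For simple $j\neq Z$ the bound is $T_*^{o(1)}$.

(c) $\|\sum_jU_j(-T)\|_{H^s}\le N^{-1/2}$.

(d) At $t=-T^{1/3}$ we have
\begin{gather*}
G_{S_l}=e^{-iT_*v^2/2}(\hat f_lg_l+e_l),\qquad G_{S_l'}=e^{iT_*v^2/2}(\hat f_l'g_l'+e_l'),\\
G_Z=e^{-iT_*v^2/2}N^{-n/8}\hat f_3\phi_Z,
\end{gather*}
where the scalar functions $\hat f_l'$ satisfy $\|\hat f_l'\|_{C^1}\le N^C$, and $\|e_l\|_{C^1_vH}+\|e'_l\|_{C^1_vH}\le N^CB^3$.
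\end{prop}

The rest of this section proves the proposition. We use the slow time $\sigma=m\log(T/|t|)$, which ranges over an interval of length at most $N\sigma_{J+1}$.

\subsection{The cascade}
First set the profiles at the spherical nodes and at $Z$ to zero. Write $G_j=\sqrt m\,X_j\phi_j$. Let $\kappa_{jk}=\int\psi_j^2\psi_k^2$, which is $3/2$ raised to the number of equal entries of $\mathbf n_j$ and $\mathbf n_k$. Put $\kappa=27/8$ and $\kappa'=9/4$. Then \eqref{I} becomes
\begin{equation}\label{toy}
i\mu\dot X_j=\Big(2\sum_k\kappa_{jk}|X_k|^2-\kappa|X_j|^2\Big)X_j+\sum_{\substack{(a,b,c)\to j\\ \text{marked}}}\kappa_{abc}\,\vartheta_{abc}\,X_a\overline{X_b}X_c .
\end{equation}
Here $\vartheta_{abc}=e^{i\Omega_{abc}/|t|}$, and $\kappa_{abc}$ equals $\kappa$ at levels $r<J$ and $\kappa'$ at level $J$.

We begin with the \emph{sharp system}, in which $\vartheta_{abc}$ is replaced at level $r$ by $\mathbf 1_r=\mathbf 1_{\{\sigma<\sigma_r\}}$. Multiply $X_j$ by $\exp(2i\mu\int\sum_k\kappa_{jk}|X_k|^2d\sigma)$. The two diagonals of each rectangle of level at most $J$ carry the same profiles. So this removes the first sum in \eqref{toy} and changes nothing else.

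The new system is symmetric in $l$. Let $\mathsf a_r,\mathsf o_r,\mathsf k,\mathsf p,\mathsf p'$ be its values at $A_{r,l},O_{r,l},K_l,P_l,P_l'$. For $r<J$,
\begin{align*}
i\mu\dot{\mathsf a}_r&=-\kappa|\mathsf a_r|^2\mathsf a_r+2\kappa\mathbf 1_{r-1}\mathsf a_{r-1}^2\bar{\mathsf o}_{r-1}+4\kappa\mathbf 1_r\bar{\mathsf a}_r\mathsf o_r\mathsf a_{r+1},\\
i\mu\dot{\mathsf o}_r&=-\kappa|\mathsf o_r|^2\mathsf o_r+2\kappa\mathbf 1_r\mathsf a_r^2\bar{\mathsf a}_{r+1}.
\end{align*}
We put $\sigma_{-1}=0$. For $\mathsf a_J$ the last term is $2\kappa'\mathbf 1_J\mathsf k\mathsf p'\bar{\mathsf p}$. Also
\[
i\mu\dot{\mathsf p}=-\kappa|\mathsf p|^2\mathsf p+2\kappa'\mathbf 1_J\bar{\mathsf a}_J\mathsf k\,\mathsf p',\qquad
i\mu\dot{\mathsf p}'=-\kappa|\mathsf p'|^2\mathsf p'+2\kappa'\mathbf 1_J\mathsf a_J\bar{\mathsf k}\,\mathsf p,
\]
and the equation for $\mathsf k$ is similar. Let $\delta$ be a small absolute constant. The nonzero initial values are
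\[
\mathsf a_0=1,\qquad \mathsf o_r=\delta^r,\qquad \mathsf k=\delta^J,\qquad \mathsf p=\delta^{J+1}.
\]

For $r<J$, let $\sigma_r$ be the first time at which $|\mathsf a_{r+1}|=\delta^{r+1}$. We prove by induction and continuity that $\sigma_r\le\delta^{1-2r}$, and that up to this time
\[
|\mathsf a_k|,|\mathsf o_k|\le2\delta^k\ \text{ for all }k,\qquad|\mathsf k|\le2\delta^J,\qquad|\mathsf p|,|\mathsf p'|\le2\delta^{J+1}.
\]
Assume these bounds. Integration gives $\mathsf a_k=O(\delta^{k+2})$ for $k\ge r+2$, and $\mathsf o_k=\delta^k(1+O(\delta))$ for $k\ge r$. It also gives $\mathsf k=\delta^J(1+O(\delta))$, $\mathsf p=\delta^{J+1}(1+O(\delta))$ and $\mathsf p'=O(\delta^{J+2})$. The nodes with $k<r$ keep their moduli after $\sigma_{r-1}$. On $[\sigma_{r-1},\sigma_r]$ the source of $\mathsf a_r$ is off, so $\mathsf a_r$ changes by a factor $1+O(\delta)$. Therefore
\[
\mathsf a_{r+1}(\sigma)=O(\delta^{r+3})-2i\mu\kappa(\sigma-\sigma_{r-1})\,(\mathsf a_r^2\bar{\mathsf o}_r)(\sigma_{r-1})\,(1+O(\delta)).
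\]
Hence $\sigma_r-\sigma_{r-1}=(1+O(\delta))\delta^{1-2r}/2\kappa$, and all the assumed bounds are improved.

Now put $\sigma_J=\sigma_{J-1}+\pi\delta^{-2J}/8\kappa'$. On this last interval $\mathsf a_J$ and $\mathsf k$ have moduli $\delta^J(1+O(\delta))$, so $\mathsf a_J\bar{\mathsf k}$ is constant up to a factor $1+O(\delta)$. The pair $(\mathsf p,\mathsf p')$ rotates through the angle $\pi/4+O(\delta)$. Thus
\begin{equation}\label{pump}
|\mathsf p|^2,\ |\mathsf p'|^2=\varrho(1+O(\delta))\quad\text{for }\sigma\ge\sigma_J,\qquad\varrho=\delta^{2J+2}/2 .
\end{equation}

The linearized flow along this solution, with no symmetry in $l$ imposed, has norm at most $N^C$ between any two times. To see this, note that on $[\sigma_{r-1},\sigma_r]$ the nodes of the active rectangles have size $O(\delta^r)$. Each lies in at most three rectangles, and the interval has length $O(\delta^{-2r})$. So these nodes cost a bounded factor in $\ell^\infty$ on each of the $J+1$ intervals. A node whose rectangles are all off decouples and rotates, which costs one factor $O(1+\sigma)$. Undoing the change of phase costs a factor $O(J(1+\sigma))$.

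\subsection{The amplification}
Fix $l\in\{1,2\}$, and write $P=P_l$, $P'=P_l'$. Let $g,g'\in\mathcal E_{S_l}$ be the factors of $G_{S_l},G_{S_l'}$. Let $\cT_j$ be multiplication by $\psi_j^2$, followed by projection onto $\mathcal E_{S_l}$. The linearization of \eqref{I} in these variables is
\begin{equation}\label{lin}
i\mu\dot g=2\sum_j|X_j|^2\cT_jg+2\vartheta X_PX_{P'}\cT_P\overline{g'},
\end{equation}
together with the same equation with $g$ and $g'$ exchanged. Again we first replace $\vartheta$ by $\mathbf 1_{J+1}$.

The operators $\cT_j$ are self-adjoint and commute with $\partial_y$. On $\cH_{S_l}$ the norm $H$ is equivalent to the Hilbert norm which uses only $y$-derivatives. Moreover $\|\cT_P\|\le6$. Indeed $\psi_P^2\le4(1-\cos2z_3)$, and the compression of $1-\cos2z_3$ to an eigenspace is diagonal, with entries $1$ or $3/2$.

On admissible modes each $\cT_j$ is a scalar. This is because a shift of the large $z$-frequency cannot be balanced by the other two, and those two can only be reflected. The scalar is $\kappa'$ for $j=P,P'$. For every other $j$, inspection of the profiles shows that it is $\kappa_{Pj}$. So the other nodes shift the frequencies of $g,g',X_P,X_{P'}$ by the same amount.

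Let $\sigma_J<\sigma<\sigma_{J+1}$, and look for $(G_{S_l},G_{S_l'})=(\alpha g_l,\alpha'g_l')$. Remove from $\alpha$ and $\alpha'$ half the phase of $X_PX_{P'}$. What remains is a constant coefficient system for $(\alpha,\overline{\alpha'})$. Its detuning and its coupling are
\[
\Big(2\kappa'-2\kappa+\frac\kappa2\Big)(|\mathsf p|^2+|\mathsf p'|^2)=-\frac98\varrho(1+O(\delta)),\qquad 2\kappa'|\mathsf p\mathsf p'|=\frac92\varrho(1+O(\delta)).
\]
So it is hyperbolic, with growth rate $\gamma=\frac98\sqrt{15}\,\varrho(1+O(\delta))$. Put $\sigma_{J+1}=\sigma_J+(\log N)^2/\gamma$. Let $E(\sigma)$ equal $e^{-\gamma(\sigma_{J+1}-\sigma)}$ on $[\sigma_J,\sigma_{J+1}]$, and extend it by constants on both sides. Thus $E(0)=e^{-(\log N)^2}$.

Since $\int_0^{\sigma_J}|\mathsf p\mathsf p'|\,d\sigma\lesssim1$, there is a solution with $|\alpha|\sim|\alpha'|\sim E$ at all times. On admissible modes the flow from $\sigma'$ to $\sigma\ge\sigma'$ is $O(E(\sigma)/E(\sigma'))$. On all modes, the energy inequality bounds the growth rate by $2|\mathsf p\mathsf p'|\,\|\cT_P\|\le12\varrho(1+O(\delta))$. This is less than $3\gamma$, because $\frac{27}8\sqrt{15}>13$. Hence the flow of \eqref{lin} on $H$ is
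\begin{equation}\label{flow}
O\big((E(\sigma)/E(\sigma'))^3\big).
\end{equation}

\subsection{The fast oscillations}
At level $r$ the true coefficient is $\vartheta=\exp(i\omega e^{(\sigma-\sigma_r)/m})$, with $|\omega|\sim1$. We use $|\vartheta-1|\lesssim e^{(\sigma-\sigma_r)/m}$ before $\sigma_r$, and integrate by parts after $\sigma_r$. This gives
\begin{equation}\label{switch}
\sup_\sigma\Big|\int_0^\sigma(\vartheta-\mathbf 1_r)\,d\sigma'\Big|\lesssim m .
\end{equation}
Write the difference between the true and the sharp solutions of \eqref{toy} by Duhamel's formula for the sharp linearized flow. Integrate by parts in the terms which contain $\vartheta-\mathbf 1_r$. The length of the interval, the flow, and the derivatives of the other factors are all bounded by $N^C$, with $C$ independent of $C_0$. So the difference is $O(mN^C)$, provided $C_0$ is large.

The same argument applies to the linearization of \eqref{toy}. It also applies to \eqref{lin}, with the weight $E$ on admissible modes and the weight $E^3$ on all modes. Therefore the bounds of the last two subsections hold for the true coefficients. From now on $X,\alpha,\alpha'$ denote the true solutions, normalized by $|\alpha|=1$ at $|t|=T^{3/4}$.

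\subsection{Proof of Proposition \ref{ode}}
Let $\chi\in C_c^\infty((-4,4))$ satisfy $0\le\chi\le1$, with $\chi=1$ on $[-3,3]$. At time $-T$ take
\begin{gather*}
G_{S_l}=\alpha(0)\hat f_lg_l,\qquad G_{S_l'}=\alpha'(0)\hat f_lg'_l,\qquad G_Z=N^{-n/8}\hat f_3\phi_Z,\\
G_j=\sqrt m\,\chi(v/\Lambda)X_j(0)\phi_j\quad\text{for the other nodes}.
\end{gather*}
We will adjust the phases of the first three at the end.

\emph{The interval $|t|\ge T^{3/4}$.} Let $v\in\operatorname{supp}\hat f_l$. Write the simple amplitudes as $X+\xi$, and the spherical pair as $\hat f_l(\alpha g_l,\alpha'g_l')+e$. The spherical profiles enter the simple equations quadratically. By \eqref{sob}, the terms of their own equation which are cubic in them have $H$ norm at most $N^C(B^3E^3+N^n\|e\|_H^3)$. Absorbing powers of $m$ into $N^C$ and using \eqref{flow}, we obtain, while $|\xi|\le1$,
\begin{align*}
|\xi(\sigma)|&\le N^C\int_0^\sigma\big(|\xi|^2+B^2E^2+\|e\|_H^2\big)\,d\sigma',\\
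\|e(\sigma)\|_H&\le N^C\int_0^\sigma\frac{E(\sigma)^3}{E(\sigma')^3}\Big(|\xi|(BE+\|e\|_H)+B^3E^3+N^n\|e\|_H^3\Big)d\sigma' .
\end{align*}
Since $N^nB^6=N^{-n/8}$, a continuity argument gives
\begin{equation}\label{xie}
|\xi|\le N^CB^2E^2,\qquad\|e\|_H\le N^CB^3E^3 .
\end{equation}
The solution depends on $v$ only through the parameter $\hat f_l(v)$. The derivatives of $\xi,e$ in this parameter satisfy the linearized integral inequalities. So \eqref{xie} holds for $\partial_v\xi$ and $\partial_ve$ as well.

\emph{The interval $|t|<T^{3/4}$.} Now each simple profile only rotates, and $\rho_k(v)=\|G_k(v)\|_{L^2}^2$ does not depend on time. We have $|\rho_k'|\le N^C$ on $[-3\Lambda,3\Lambda]$. At a spherical node $j$, the linear part of \eqref{II} is
\[
\frac{2\mu}{|t|}\sum_{k\text{ simple}}\rho_k\Big(v+\frac{x_j-x_k}t\Big)\cT_k .
\]
Its flow $\mathcal U(t,v)$ is unitary, and it acts on admissible modes by a scalar phase.

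We claim that $\|\partial_v\mathcal U\|\le N^C$ for $|v|\le2\Lambda$. Use Duhamel's formula for $\partial_v\mathcal U$. While $|x_j-x_k|\le\Lambda|t|$, apply the bound on $\rho_k'$. At later times, $\partial_v$ acts on the coefficient as $-t^2(x_j-x_k)^{-1}\partial_t$. An integration by parts then gives a contribution $O(J\log T)$. This proves the claim.

The remaining terms of \eqref{II} are cubic in $G_{S_l},G_{S_l'}$. We estimate them and their $v$-derivatives as above. It follows that each spherical profile is a scalar phase times its admissible part at $|t|=T^{3/4}$, plus an error of size $N^CB^3$ in $C^1_vH$. The phase has $C^1$ norm at most $N^C$.

\emph{Conclusion.} By \eqref{sob}, the spherical profiles are at most $N^{-n/16+C}$ in $W$. The conservation laws bound each simple profile by $O(\sqrt m)$. This gives (a).

Differentiate \eqref{I} and \eqref{II} in $v$. By (a), the highest derivative appears with a coefficient of norm $O(1/N|t|)$. Gronwall's inequality and induction bound each $v$-derivative by a fixed power of $NT^{1/N}$. The same bound holds for the scalar phases above.

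Both systems are invariant under
\[
(G_{S_l},G_{S_l'})\mapsto(e^{i\theta_l(v)}G_{S_l},e^{-i\theta_l(v)}G_{S_l'}),\qquad G_Z\mapsto e^{i\theta_3(v)}G_Z .
\]
Choose $\theta_1,\theta_2,\theta_3$ so that the scalar phases at $S_1,S_2,Z$ equal $e^{-iT_*v^2/2}$ at $t=-T^{1/3}$. This gives (d). The other simple profiles are unchanged, so (b) holds too.

Finally, the simple nodes which are nonzero at time $-T$ have logarithmic frequencies, by Lemma \ref{freq}(c). Their contribution to (c) is at most $\Lambda^{s+1}(\sqrt m+N^{-n/8})$, times a fixed power of $\log N$. The spherical nodes contribute at most $e^{-(\log N)^2}$ times a fixed power of $N$. This proves (c). \qed

\section{The Cubic Correction}\label{s3}

In this section time is measured from $-T_*$. Let $\theta$ be a large constant, to be fixed in terms of $d$. Put
\[
D=\theta^4,\qquad M=DN,\qquad t_0=\frac1{100M},\qquad t_c=-\frac D{M^2},\qquad\fM=\theta\Lambda^{-1}N^{-n}.
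\]
We write $C_d$ and $c_d$ for positive constants independent of $\theta$ and $N$. The norms $H^\circ,W^\circ$ are defined like $H,W$, but with the derivatives $\Lambda^{-1}\partial_x$, $M^{-1}\partial_{z_1}$, $M^{-1}\partial_{z_2}$, $\partial_{z_3}$ and $N^{-1}\partial_y$. Let $\mathcal O$ be the cell where $0<z_1,z_2,z_3<\pi$. On it, put $L_i=z_i-\frac\pi2+it\partial_{z_i}$.

Given $g_1,g_2$, define the free waves
\[
u_l=e^{it\Delta/2}(f_lg_l),\quad l=1,2,\qquad u_3=N^{-n/8}e^{it\Delta/2}(f_3\phi_Z),\qquad u^{(0)}=u_1+u_2+u_3 .
\]
With $t_-=T_*-T^{1/3}$, define the correction
\[
u^{(1)}(t)=-i\mu\int_{t_-}^te^{i(t-t')\Delta/2}\Big(|u^{(0)}|^2u^{(0)}-|u_1+u_2|^2(u_1+u_2)\Big)dt' .
\]

\begin{prop}\label{holo}
There are admissible $g_1,g_2$ and a free wave $b$, odd in each $z_i$, such that
\begin{equation}\label{flat}
\big\|u^{(1)}(t)-\mathbf 1_{\{t\ge-t_0\}}b(t)\big\|_{\Sigma^\infty}\le N^{-3n/8+C},\qquad t_-\le t\le t_0 .
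\end{equation}
We have $b=e^{iq\cdot(\zeta,\eta)-i|q|^2t/2}\,b^\circ(t,x,z,y)$ with $q$ logarithmic, and $\|b\|_{L^2}^2=\fM$. For $-t_0\le t<0$ and $i=1,2$,
\begin{equation}\label{bb}
\|b^\circ\|_{H^\circ}\le C_d\sqrt\fM,\qquad\|b^\circ\|_{W^\circ}\le\frac{C_d\sqrt\theta}{M|t|},\qquad\|L_ib\|_{L^2(\mathcal O)}\le\frac{C_d\sqrt\fM}M .
\end{equation}
At time $t_c$, half of the mass of $b$ lies in a set of measure at most $C_d\Lambda^{-1}N^{-n-2}$.
\end{prop}

\subsection{The correlated waves}
Consider the free wave $\Phi=F(t,z_1)F(t,z_2)\prod_{i=1}^nF^\flat(t,y_i)$, where
\[
F=\sum_{k\text{ odd}}\varphi\Big(\frac kM\Big)e^{-ik^2t/2}\cos k\Big(z-\frac\pi2\Big),\qquad
F^\flat=\sum_{k\text{ even}}\varphi\Big(\frac kN\Big)e^{iky-ik^2t/2}.
\]
For odd $k$ we have $\cos k(z-\frac\pi2)=\pm\sin kz$. When $|t|\le5t_0$, these waves travel a distance of at most $1/10$. By Poisson summation they agree on each period cell with a free wave on the line, up to $O(N^{-\infty})$. Hence
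\begin{equation}\label{disp}
|F|\le CM\langle M^2t\rangle^{-1/2},\qquad|F^\flat|\le CN\langle N^2t\rangle^{-1/2}.
\end{equation}
In particular $|\Phi|\le\Phi_*$ for $t_0\le|t|\le5t_0$, for a number $\Phi_*\sim N^{n/2+1}$.

Let $\omega$ be a logarithmic real number, chosen below. Expand the $6\pi$-periodic extension of $\varphi(-t/t_0)e^{i\omega t}\Phi(t)$ as
\[
\sum_{\ell,k_1,k_2}e^{i\ell t/3}\sin(k_1z_1)\sin(k_2z_2)\,\Psi_{\ell k_1k_2}(y),\qquad\|\Psi_{\ell k_1k_2}\|_{L^\infty}\le4\Phi_* .
\]
Let $\Psi$ be the part of this sum with $|\ell|\le N^3$. The omitted part is $O(N^{-\infty})$.

Let $\Gamma_0$ and $\Gamma$ be the sets of $k\in(2\Z)^n$ with $|k|_\infty\le N$ and $|k|_\infty\le3N$, respectively. Consider indices $\iota=(\ell,k_1,k_2,a_1,a_2)$, where $(\ell,k_1,k_2)$ occurs in $\Psi$ and $a_1,a_2$ are values of $|k|^2$ on $\Gamma$. There are at most $N^C$ such indices. The matrix
\[
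\mathsf U_\iota(k,k')=\frac{\widehat\Psi_{\ell k_1k_2}(k-k')}{4\Phi_*}\,\mathbf 1_{\{|k|^2=a_1\}}\,\mathbf 1_{\{|k'|^2=a_2,\ k'\in\Gamma_0\}}
\]
is a compression of a multiplication operator of norm at most one. So it is a contraction on $\ell^2(\Gamma)$. There are therefore jointly circular Gaussian vectors $\gamma_\iota,\gamma_\iota'$, each with identity covariance, such that $\mathbb E\,\gamma_\iota(k)\overline{\gamma_\iota'(k')}=\mathsf U_\iota(k,k')$. We take these pairs independent for different $\iota$.

Choose $\lambda_\iota\in\Z^6$ with first coordinate $\frac12(k_2^2-k_1^2+a_2-a_1)$ and second coordinate $\ell$. By Lagrange's theorem the other four coordinates can be chosen so that $k_2^2+2+a_2+|\lambda_\iota|^2=R$. Then also $k_1^2+2+a_1+|\lambda_\iota+e_1|^2=R+1$. For $\beta>0$ put
\begin{align*}
g_1&=\beta\sum_\iota\sin(k_1z_1)\sin z_2\sin z_3\ e^{i(\lambda_\iota+e_1)\cdot\zeta+ip_{S_1}\cdot\eta}\sum_{k\in\Gamma,\ |k|^2=a_1}\gamma_\iota(k)e^{ik\cdot y},\\
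g_2&=\beta\sum_\iota\sin z_1\sin(k_2z_2)\sin z_3\ e^{i(\lambda_\iota+e_2/3)\cdot\zeta+ip_{S_2}\cdot\eta}\sum_{k\in\Gamma,\ |k|^2=a_2}\gamma'_\iota(k)e^{ik\cdot y}.
\end{align*}
Then $g_l\in\cH_{S_l}$. Under the linear flow, $g_1$ has a single time frequency. The term $\iota$ of $g_2$ acquires the factor $e^{-i\ell t/3}$ and a phase independent of $\iota$. Summing over $a_1,a_2$ and $k'\in\Gamma_0$, we find
\begin{equation}\label{mean}
\mathbb E\Big[e^{it\Delta/2}g_1\cdot\overline{e^{it\Delta/2}g_2}\Big]=\frac{\beta^2|\Gamma_0|}{4\Phi_*}\,\Psi\,\sin z_1\sin z_2\sin^2z_3\ e^{iq'\cdot(\zeta,\eta)-i\omega't}.
\end{equation}
By Lemma \ref{freq}(c), $q'$ and $\omega'$ are logarithmic and independent of $\omega$. Put $q=q'+(0,p_Z)$. Choose $\omega$ so that, after multiplication by $e^{it\Delta/2}\phi_Z$, all scalar time phases combine to $e^{-i|q|^2t/2}$.

\subsection{The converging wave}
Let $\mathsf f(t,x)$ be the product of the $x$-factors in $u_1\overline{u_2}u_3$. Define
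\[
b(t)=-i\mu\,\mathsf c\int\varphi\Big(-\frac{t'}{t_0}\Big)e^{i(t-t')\Delta/2}\Big[\mathsf f(t')\,\Phi(t')\sin^2z_1\sin^2z_2\sin^3z_3\ e^{iq\cdot(\zeta,\eta)-i|q|^2t'/2}\Big]dt',
\]
where $\mathsf c=\sqrt2\,N^{-n/8}\beta^2|\Gamma_0|/\Phi_*$. This is the Duhamel integral of the part of $2\,\mathbb E[u_1\overline{u_2}u_3]$ supported in $[-2t_0,-t_0]$, up to the truncation error in $\Psi$.

For fixed $t'$ the integrand is a product of one dimensional free waves. Since $\Lambda^2t_0=o(1)$, its $x$-factor at $t=0$ is a fixed Schwartz function of $\Lambda x$, up to $o(1)$. Its $z_3$-factor is $\sin^3z_3+o(1)$, and its $y$-factors are $F^\flat$. Its $z_1$- and $z_2$-factors have the form of $F$, with $\varphi(k/M)$ replaced by
\[
\frac12\varphi\Big(\frac kM\Big)+\frac14\sum_\pm\varphi\Big(\frac{k\pm2}M\Big)e^{-it'((k\pm2)^2-k^2)/2}.
\]
This is a bump function which is smooth at scale $M$, uniformly in $t'$ and $\theta$. Its argument has modulus at most $1/10$.

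There is thus no cancellation in the integral over $t'$, and $\|b\|_{L^2}$ is comparable to $\mathsf c\,t_0\Lambda^{-1/2}MN^{n/2}$, with constants independent of $\theta$. We choose $\beta$ so that $\|b\|_{L^2}^2=\fM$. Then
\begin{equation}\label{beta}
\beta^2|\Gamma_0|\sim NB^2 .
\end{equation}
Each factor obeys \eqref{disp} with its scaled derivatives, and $L_i$ commutes with the free flow on the line. This gives \eqref{bb}. At time $t_c$ we have $M|t_c|=1/N$ and $N^2|t_c|\le1$. So half of the mass lies where $|x|\le C_d/\Lambda$, where $z_1,z_2$ are within $C_d/N$ of $\frac\pi2+\pi\Z$, and where $y$ is within $C_d/N$ of $\pi\Z^n$. This proves the last assertion of Proposition \ref{holo}.

\subsection{Proof of \eqref{flat}}
Each term in the integrand of $u^{(1)}$ is the product of an $x$-factor and a $Y$-factor. The $x$-factor has $\Sigma$ norm at most $N^C\langle t'\rangle^{-1}$. Since $\log T\le N^C$, it suffices to bound the $Y$-factors by $N^{-3n/8+C}$ in $L^\infty$. These are trigonometric polynomials in $(t,t',Y)$, with frequencies at most $N^C$ and periods at most $N$. Their scaled derivatives are controlled by Bernstein's inequality. They have degree at most two in the Gaussian variables.

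Consider first a centered term, at fixed $(t,t',Y)$. Apart from the powers of $N^{-n/8}$ coming from $u_3$, it is a sum of at most $N^C$ expressions of the form
\[
\beta\sum_kc(k)\gamma(k)\qquad\text{or}\qquad\beta^2\sum_{k,k'}c(k,k')\big(\gamma(k)\tilde\gamma(k')-\mathbb E\,\gamma(k)\tilde\gamma(k')\big).
\]
Here $|c|\lesssim1$, and $\gamma,\tilde\gamma$ are among the vectors $\gamma_\iota,\gamma_\iota'$ and their conjugates. The joint covariance has norm at most $2$. So the standard deviations are $O(\beta|\Gamma|^{1/2})$ and $O(\beta^2|\Gamma|)$, respectively.

Gaussian hypercontractivity gives the same bounds for moments of any fixed order $p$. For $p$ large in terms of $d$, Bernstein's inequality passes from $L^p$ to $L^\infty$ in $(t,t',Y)$ with a loss of at most $N$. By \eqref{beta}, with positive probability all the linear terms are at most $N^CB$, and all the centered quadratic terms at most $N^CB^2$. This includes $g_1,g_2$ themselves. Fix such a realization. Then $g_1,g_2$ are admissible, and all centered terms obey the required bound.

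It remains to treat the means. The term $|u_3|^2u_3$ has the required size. By circularity, terms containing $u_lu_{l'}$ with $l,l'\in\{1,2\}$ have mean zero. The mean of $|e^{it\Delta/2}g_l|^2$ is a function of $z$ whose Fourier coefficients have $\ell^1$ norm at most $N^CB^2$, which is acceptable.

We are left with \eqref{mean} and its conjugate. The supports of $\hat f_1$ and $\hat f_2$ are $2\Lambda$ apart. So for $|t'|\ge1$ the $x$-factor is $O((\Lambda^2|t'|)^{-\infty})$, and these times are negligible. Up to $O(N^{-\infty})$, only $t'\in[-2t_0,-t_0]$ contributes.

The conjugate term produces translates of $e^{i(t-t')\Delta/2}\overline{\Phi(t')}=\overline{\Phi(2t'-t)}$, multiplied by unimodular factors. For $t'\le t\le t_0$ we have $-5t_0\le2t'-t\le-t_0$, so this is bounded by $\Phi_*$. In the same way \eqref{mean} produces translates of $\Phi(t)$, which are bounded by $\Phi_*$ for $-2t_0\le t\le-t_0$. Both contributions are at most $N^{-n/8+C}B^2$. For $t\ge-t_0$ the contribution of \eqref{mean} is $b$. This proves \eqref{flat} and Proposition \ref{holo}. \qed

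\section{Small Data Concentration}\label{s4}

Apply Proposition \ref{ode} to the functions $g_1,g_2$ of Proposition \ref{holo}. Let $u$ be the solution of \eqref{nls} with $u(-T)=\sum_jU_j(-T)$. These data are smooth, compactly supported and odd in each $z_i$, with $H^s$ norm at most $N^{-1/2}$.

\begin{prop}\label{split}
Measure time from $-T_*$. The solution $u$ exists up to time $-t_0$. The solution $\tilde u$ with $\tilde u(-t_0)=u(-t_0)-b(-t_0)$ exists on $[-t_0,t_0]$, and satisfies there
\begin{equation}\label{small}
\|\tilde u\|_W\le N^{-n/16+C}.
\end{equation}
\end{prop}

\subsection{The approximate solution}
In this subsection we return to the original time. We use the identity
\begin{equation}\label{lens}
|t|^{-1/2}e^{ix^2/2t}G(x/t)=e^{-i\pi/4}e^{it\partial_x^2/2}\big(e^{-ix^2/2t}\check G\big),\qquad t<0 .
\end{equation}
By gauge invariance we may ignore the constant $e^{-i\pi/4}$.

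For $|t|\ge T^{1/3}$, put $U=\sum_jU_j$. At $t=-T^{1/3}$, removing the factor $e^{-ix^2/2t}$ in \eqref{lens} changes each $U_j$ by $T^{-1/3+o(1)}$ in $H$. We remove it for the nodes $S_l,S_l',Z$. By Proposition \ref{ode}(d), $U_{S_1}+U_{S_2}+U_Z$ then becomes $u^{(0)}$, up to an error $N^CB^3$ in $\Sigma$. Here $\Sigma$ is centered at time $-T_*$. Let $u_c$ be the exact solution with these data.

Apply Lemma \ref{stab2} with $V=u^{(0)}+u^{(1)}$. Its residual consists of $|u_1+u_2|^2(u_1+u_2)$ and of terms containing $u^{(1)}$. By \eqref{flat} and \eqref{tri}, it has $\Sigma$ norm at most $\langle t+T_*\rangle^{-1}N^C(B^3+N^{-5n/8})$. So $u_c$ exists up to time $-T_*-t_0$, and stays within $N^CB^3$ of $V$.

Similarly, $U_{S_l'}$ gives an exact solution $u_l'$. Here we apply Lemma \ref{stab2} centered at time $T_*$ and position $x_{S_l'}$, and take for $V$ the free wave with data $f_l'g_l'$. For $|t|<T^{1/3}$ we put
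\[
U=u_c+u_1'+u_2'+\sum_{j\text{ simple},\ j\ne Z}U_j .
\]

We estimate the residual of $U$ in $L^1_tH$ on a block $|t|\sim\lambda$, where $T_*/2\le\lambda\le T$. A direct computation gives
\[
U_a\overline{U_b}U_c=|t|^{-3/2}e^{i\Omega_{abc}/|t|}e^{i(x-x_a+x_b-x_c)^2/2t}\times(\text{product of the three profiles}).
\]
By Lemma \ref{closed}, the residual consists of the following terms.

(i) The terms $t^{-2}\partial_v^2G_j$. They contribute $\lambda^{-1+o(1)}$, by Proposition \ref{ode}(b).

(ii) The error from ignoring the shifts of $v$ in \eqref{I}. It contributes $T^{1/2+o(1)}/\lambda\le\lambda^{-1/3+o(1)}$, since $\lambda\gtrsim T^{3/4}$.

(iii) For $|t|<T^{1/3}$, the interactions of $u_c,u_1',u_2'$ with each other and with the remaining waves. By the $\Sigma$ bounds, multiplying one of these three by $x$ minus its center gives a function of $H$ norm at most $T^{1/3+o(1)}$. The remaining waves are supported within $T^{1/3+o(1)}$ of their centers. The relevant centers are $T^{1/2-o(1)}$ apart. These terms contribute $T^{-1/6+o(1)}\le\lambda^{-1/3}$.

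(iv) Oscillatory terms. These are the interactions which are not resonant in $Y$, and the marked interactions omitted from \eqref{II}.

We treat (iv) by a correction. There are $\lambda^{o(1)}$ terms, one for each triple of modes. Pull such a term back by the free flow, using \eqref{lens} centered at $x_a-x_b+x_c$. It becomes
\[
|t|^{-1}e^{i(\omega t+\Omega_{abc}/|t|)}\mathsf F(t).
\]
Both $\mathsf F$ and $t\partial_t\mathsf F$ have size $\lambda^{o(1)}$ in $H$, also after multiplication by the distance to that center. Here we use that the product vanishes unless $x_a,x_b,x_c$ are within $O(\Lambda|t|)$ of each other.

In the nonresonant case $|\omega|\gtrsim Q^{-2}$. On the block, either the first derivative of the phase is $\gtrsim|\omega|$, or the second is $\gtrsim|\omega|/\lambda$. By van der Corput's lemma, the integral over any subinterval is at most $\lambda^{-1/2+o(1)}$. In the marked case $\omega=0$, $|\Omega_{abc}|=T^{1-o(1)}$ and $\lambda\lesssim T^{3/4}$. The integral is then at most $\lambda^{1+o(1)}/|\Omega_{abc}|\le\lambda^{-1/3+o(1)}$.

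Let $\mathcal D$ be the Duhamel integral from $-T$ which cancels the terms (iv). We sum over blocks, and use the weighted bound together with the one dimensional dispersive estimate. This gives
\[
\|\mathcal D(t)\|_H\le|t|^{-1/3+o(1)},\qquad\|\mathcal D(t)\|_W\le|t|^{-5/6+o(1)} .
\]
By Proposition \ref{ode}(a) and Lemma \ref{stab2}, $V=U+\mathcal D$ satisfies \eqref{rate}. The new cubic terms containing $\mathcal D$ contribute $\lambda^{-1/3+o(1)}$. Hence Lemma \ref{stab1} applies, first up to $-T^{1/3}$ and then up to $-T_*-t_0$. It gives
\[
\|u-U-\mathcal D\|_H\le|t|^{-1/3+o(1)} .
\]

At time $-T_*-t_0$, replace $u_c$ by the solution with data $u_c-b$. By \eqref{flat}, Lemma \ref{stab2} applies to it up to time $-T_*+t_0$, with $V=u^{(0)}+u^{(1)}-b$. We then repeat the argument above on this short interval. So $\tilde u$ stays within $T_*^{-1/3+o(1)}$ of the modified $U+\mathcal D$. The three exact solutions obey \eqref{small} by Lemma \ref{stab2}. All other terms are $O(N^{-\infty})$ in $W$, because $T_*$ exceeds every power of $N$. This proves Proposition \ref{split}. \qed

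\subsection{The focusing stage}
From now on time is measured from $-T_*$. Put $w=u-\tilde u$. Write $\nabla_\perp$ for the gradient in all variables except $z_1,z_2$.

\begin{lemma}\label{bubble}
If $\theta$ is large, then $u$ exists up to time $t_c$. At that time
\begin{gather*}
\|w\|_{L^2}^2\le C_d\fM,\qquad\|\partial_{z_3}w\|_{L^2}^2\le C_d\fM,\qquad\|\nabla_\perp w\|_{L^2}^2\le C_dN^2\fM,\qquad\|\nabla w\|_{L^2}^2\le C_dM^2\fM,\\
\sum_{i=1,2}\|L_iw\|_{L^2(\mathcal O)}^2\le C_dM^{-2}\fM,\qquad c_d\theta N^2\fM\le\|w\|_{L^4}^4\le N^C\fM .
\end{gather*}
\end{lemma}

\begin{proof}
Let $w_0$ be the solution of \eqref{nls} with $w_0(-t_0)=b(-t_0)$. After removing the plane wave factor, both $w_0$ and $b$ depend only on $(t,x,z,y)$. Let $e$ be their difference. The Moser and Sobolev inequalities give
\begin{gather*}
\frac d{dt}\|e\|_{H^\circ}\le C_d\big(\|b^\circ\|_{W^\circ}^2+\|e\|_{L^\infty}^2\big)\big(\sqrt\fM+\|e\|_{H^\circ}\big),\\
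\|e\|_{L^\infty}\le C_d(\Lambda M^2N^n)^{1/2}\|e\|_{H^\circ}.
\end{gather*}
Suppose that $\int\|e\|_{L^\infty}^2dt\le1$ and $\|e\|_{H^\circ}\le\sqrt\fM$. In the first inequality, the source which does not contain $e$ is only $|b|^2b$; all other terms are at most $C_d(\|b^\circ\|_{W^\circ}^2+\|e\|_{L^\infty}^2)\|e\|_{H^\circ}$. Hence \eqref{bb} and Gronwall's inequality give, for $t\le t_c$,
\[
\|e(t)\|_{H^\circ}\le\frac{C_d\theta}{M^2|t|}\sqrt\fM\le C_d\theta^{-3}\sqrt\fM,\qquad\int_{-t_0}^{t}\|e\|_{L^\infty}^2dt'\le\frac{C_d\theta^3}D=\frac{C_d}\theta .
\]
This closes the continuity argument. Using more derivatives, we also get $\int_{-t_0}^{t_c}\|w_0\|_W^2dt\le1$ for $\theta$ large. The upper bounds which do not involve $L_i$ follow for $w_0$. At least a quarter of the mass $\fM$ of $w_0$ lies in the set of Proposition \ref{holo}. So the Cauchy--Schwarz inequality gives the lower bound in $L^4$.

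In $\mathcal O$, the function $L_iw_0$ solves the linear equation with source $\mu(2|w_0|^2L_iw_0-w_0^2\overline{L_iw_0})$. It vanishes on the faces normal to the other $z$-directions. On the two faces normal to $z_i$, oddness gives $w_0=\partial_{z_i}^2w_0=0$. So its outward mass flux there is $-\frac\pi2t\,|\partial_{z_i}w_0|^2\ge0$. Hence
\[
\frac d{dt}\|L_iw_0\|_{L^2(\mathcal O)}^2\le2\|w_0\|_{L^\infty}^2\|L_iw_0\|_{L^2(\mathcal O)}^2,
\]
and \eqref{bb} gives the bound for $L_iw_0$.

Finally, the residual of $\tilde u+w_0$ is at most $N^{-n/16+C}\sqrt\fM$ in $H$, by \eqref{small}. Gronwall's inequality and \eqref{sob} give
\[
\|w-w_0\|_H\le N^{-n/16+C}\sqrt\fM,\qquad\|w-w_0\|_{L^\infty}\le N^{-n/16+C}
\]
on $[-t_0,t_c]$. All the bounds therefore pass from $w_0$ to $w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
By Lemma \ref{bubble}, $\|w(t_c)\|_{L^\infty}^2\ge\|w\|_{L^4}^4/\|w\|_{L^2}^2\gtrsim N^2$. With \eqref{small} this gives $\|u(t_c)\|_{L^\infty}\gtrsim N$. Translate the initial time to $0$ and apply \eqref{scale}. The data then have $H^s$ norm $O(Q^{s+1}N^{-1/2})$. Letting $N\to\infty$ proves (a).

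For (b), let $\mathcal G_K\subset H^s$ be the set of data whose solution exceeds $K$ in $L^\infty$ at some time $t\ge0$. It is open by continuous dependence. If $u_0\notin\mathcal G_K$, then its solution $u$ is global. By (a), there is a solution $v$ with arbitrarily small data such that $\|v(t_1)\|_{L^\infty}>2K$ at some time $t_1$. As $x_0\to\infty$, the interaction of $u$ with $v(\cdot-x_0)$ tends to zero in $L^1([0,t_1];H^s)$. So the solution with data $u_0+v(0,\cdot-x_0)$ is close to their sum on $[0,t_1]$. For large $x_0$ these data lie in $\mathcal G_K$. Thus $\mathcal G_K$ is dense, and Baire's theorem gives (b). \qed

\section{The Virial Estimate}\label{s5}

Let $\mu=-1$ and $t_1=M^{-2}$. Suppose that $u$ exists up to time $t_1$. We derive a contradiction, which proves Theorem \ref{thm2} after the rescaling \eqref{scale}.

All integrals in space are over $\mathcal O$. The function $w$ vanishes on $\partial\mathcal O$ and solves
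\[
\Big(i\partial_t+\frac12\Delta\Big)w=-|w|^2w-\partial_{\bar w}\mathcal P(\tilde u,w),
\]
where
\[
\mathcal P(h,w)=\tfrac12\big(|w+h|^4-|w|^4-|h|^4\big)-2\operatorname{Re}\big(|h|^2h\bar w\big).
\]
By \eqref{small} and the equation, $\tilde u$, $\nabla\tilde u$ and $\partial_t\tilde u$ are bounded by $\varepsilon=N^{-n/16+C}$. For $|h|\le1$,
\[
|\partial_{\bar w}\mathcal P|\lesssim|h|(|w|+|w|^2),\qquad|\mathcal P|\lesssim|h|(|w|^2+|w|^3),\qquad|\nabla_h\mathcal P|\lesssim|w|^2+|w|^3 .
\]

Introduce the weight $\mathsf w=(z_1-\frac\pi2)^2+(z_2-\frac\pi2)^2+M^{-2}(z_3-\frac\pi2)^2$, and put
\begin{gather*}
\mathcal V=\int\mathsf w|w|^2,\qquad\mathcal I=\operatorname{Im}\int\bar w\,\nabla\mathsf w\cdot\nabla w,\\
\mathcal E=\int|\nabla w|^2-|w|^4,\qquad\mathcal Z=\int|w|^2+|w|^3 .
\end{gather*}
The mass identity gives $\mathcal V'=\mathcal I+O(\varepsilon\mathcal Z)$. The quantity $\mathcal E-2\int\mathcal P$ changes only through the time dependence of $\tilde u$. Hence
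\[
\mathcal E(t)=\mathcal E(t_c)+O\Big(\varepsilon\mathcal Z(t_c)+\varepsilon\mathcal Z(t)+\varepsilon\int_{t_c}^t\mathcal Z\Big).
\]

In the momentum identity, $\mathcal P$ contributes terms bounded by $\int|w\,\partial_{\bar w}\mathcal P|$, and the term $2\operatorname{Re}\int\overline{\partial_{\bar w}\mathcal P}\,\nabla\mathsf w\cdot\nabla w$. In the latter write
\[
2\operatorname{Re}\big(\overline{\partial_{\bar w}\mathcal P}\,\nabla w\big)=\nabla\big[\mathcal P(\tilde u,w)\big]-\nabla_h\mathcal P\cdot\nabla\tilde u
\]
and integrate by parts. All these terms are $O(\varepsilon\mathcal Z)$. Therefore
\begin{align*}
\mathcal I'&=\int\nabla^2\mathsf w(\nabla w,\nabla\bar w)-\frac12\int\Delta\mathsf w\,|w|^4-\frac12\int_{\partial\mathcal O}\partial_\nu\mathsf w\,|\partial_\nu w|^2+O(\varepsilon\mathcal Z)\\
&\le2\mathcal E-M^{-2}\|w\|_{L^4}^4+O(\varepsilon\mathcal Z).
\end{align*}
Here we used $\nabla^2\mathsf w\le2\,\mathrm{Id}$, $\Delta\mathsf w=4+2M^{-2}$, and $\partial_\nu\mathsf w>0$ for the outward normal $\nu$. Integrating twice,
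\begin{equation}\label{vir}
0\le\mathcal V(t)\le\mathcal Q(t)-M^{-2}\int_{t_c}^t(t-t')\|w\|_{L^4}^4dt'+O\Big(\varepsilon\mathcal Z(t_c)+\varepsilon\int_{t_c}^t\mathcal Z\Big),
\end{equation}
where $\mathcal Q(t)=\mathcal V(t_c)+\mathcal I(t_c)(t-t_c)+\mathcal E(t_c)(t-t_c)^2$.

Complete the square in $z_1$ and $z_2$. With all functions evaluated at time $t_c$, we get for $0\le t\le t_1$
\[
\mathcal Q(t)\le\sum_{i=1,2}\big\|(L_i-it\partial_{z_i})w\big\|_{L^2}^2+(t-t_c)^2\big(\|\nabla_\perp w\|_{L^2}^2-\|w\|_{L^4}^4\big)+C_dM^{-2}\fM .
\]
The last term bounds the contribution of $z_3$ to $\mathcal V$ and $\mathcal I$. We have $t_c^2N^2=M^{-2}$ and $|t_c|\le t-t_c\le2|t_c|$. So Lemma \ref{bubble} gives $\mathcal Q(t)\le(C_d-c_d\theta)M^{-2}\fM$. Fix $\theta$ so large that
\[
\mathcal Q(t)\le-M^{-2}\fM,\qquad0\le t\le t_1 .
\]

It remains to absorb the errors, for which no pointwise bound on $w$ is available. Put
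\[
\mathcal S=\int_{t_c}^{t_1}(t_1-t)^2\|w\|_{L^4}^4\,dt,
\]
and average \eqref{vir} over $t\in[0,t_1]$. Since $\mathcal Z(t_c)\le N^C\fM$, this yields
\[
M^{-2}\Big(\fM+\frac12\mathcal S\Big)\le N^C\varepsilon\Big(\fM+\int_{t_c}^{t_1}(t_1-t)\mathcal Z\,dt\Big).
\]
We have $(t_1-t)|w|^3\le(t_1-t)^2|w|^4+|w|^2$. Also $\frac d{dt}\|w\|_{L^2}\lesssim\varepsilon(\|w\|_{L^2}+\|w\|_{L^4}^2)$. By the Gronwall and Hardy inequalities,
\[
\int_{t_c}^{t_1}\|w\|_{L^2}^2\,dt\lesssim\fM+\mathcal S .
\]
Hence $M^{-2}(\fM+\mathcal S)\le N^{-n/16+C}(\fM+\mathcal S)$. This is false when $n$ and $N$ are large. So $u$ blows up no later than $t_1$, and Theorem \ref{thm2} follows. \qed

\section{Additional Estimates}\label{s6}

The residual of a function $V$ is $\mathcal F=(i\partial_t+\frac12\Delta)V-\mu|V|^2V$.

\begin{lemma}\label{stab1}
Let $[t_a,t_b]\subset[-T,-T_*/2]$. Suppose that
\begin{equation}\label{rate}
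\int_t^{t'}\|V\|_W^2\lesssim1+N^{-1}\log|t/t'|,\qquad t_a\le t\le t'\le t_b,
\end{equation}
and that $\|\mathcal F\|_{L^1H}\le\lambda^{-1/3+o(1)}$ on each block $|t|\sim\lambda$. If a solution satisfies $\|(u-V)(t)\|_H\le|t|^{-1/3+o(1)}$ at $t=t_a$, then it exists and satisfies such a bound on $[t_a,t_b]$.
\end{lemma}

\begin{proof}
Let $e=u-V$. By Moser's inequality, the source in the equation for $e$ has $H$ norm $O((\|V\|_W^2+\|e\|_{L^\infty}^2)\|e\|_H+\|\mathcal F\|_H)$. As long as $\int\|e\|_{L^\infty}^2dt\le1$, Gronwall's inequality and \eqref{rate} give the stated bound, because
\[
\sum_{\lambda\gtrsim|t|}\lambda^{-1/3+o(1)}(\lambda/|t|)^{o(1)}\le|t|^{-1/3+o(1)} .
\]
Now apply the $L^4_tL^\infty_x$ Strichartz estimate on the line, for functions with values in a Hilbert space, together with \eqref{sob}. This gives $\|e\|_{L^4_tL^\infty}\le\lambda^{-1/3+o(1)}$ on each block. So $\int\|e\|_{L^\infty}^2dt\le\lambda^{-1/6+o(1)}$ on each block. The sum over blocks is $o(1)$, which closes the continuity argument.
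\end{proof}

For the second lemma we use the product estimate
\begin{equation}\label{tri}
\|f\bar gh\|_\Sigma\le N^C\langle t\rangle^{-1}[f]\,[g]\,\|h\|_\Sigma,\qquad[f]=\min\big\{\|f\|_{\Sigma^\infty},\,N^{n/2}\|f\|_\Sigma\big\},
\end{equation}
which also holds with the roles of the three factors permuted. To prove it, note that $L=x+it\partial_x$ satisfies $L(f\bar gh)=(Lf)\bar gh-f\overline{Lg}\,h+f\bar g\,Lh$. In $Y$, put two factors in $L^\infty$. For these use the norm $\Sigma^\infty$, or use \eqref{sob} on factors carrying at most half of the derivatives. In $x$, put two factors in $L^\infty$. For $|t|\ge1$ use $\|f\|_{L^\infty_x}^2\le|t|^{-1}\|f\|_{L^2_x}\|Lf\|_{L^2_x}$, and for $|t|\le1$ use the Sobolev inequality.

\begin{lemma}\label{stab2}
Let $[t_a,t_b]\subset[-T,T]$. Suppose that on this interval
\[
\|V\|_{\Sigma^\infty}\le N^{-n/8+C},\qquad\|\mathcal F\|_\Sigma\le\langle t\rangle^{-1}N^CB^3 .
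\]
If a solution satisfies $\|u-V\|_\Sigma\le N^CB^3$ at $t=t_a$, then it exists and satisfies such a bound on $[t_a,t_b]$. Moreover
\[
\|u(t)\|_W\le\langle t\rangle^{-1/2}N^{-n/16+C},\qquad\int_{t_a}^{t_b}\|u\|_W^2\,dt\le1 .
\]
\end{lemma}

\begin{proof}
The free flow preserves the time dependent norm $\Sigma$, up to equivalence. For $e=u-V$, estimate \eqref{tri} gives
\[
\|e(t)\|_\Sigma\le N^CB^3+N^C\int_{t_a}^t\langle t'\rangle^{-1}\Big(B^3+\big(N^{-n/4}+N^n\|e\|_\Sigma^2\big)\|e\|_\Sigma\Big)dt' .
\]
Since $\log T\le N^C$ and $N^nB^6=N^{-n/8}$, a continuity argument gives $\|e\|_\Sigma\le N^CB^3$. The bounds in $W$ follow from \eqref{sob} and the inequality for $L$ above, because $N^{n/2}B^3=N^{-n/16}$.
\end{proof}

\end{document}
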